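\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\partial}

\begin{document}

\title{Generalised Dehn fillings, linking numbers and taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct co-oriented taut foliations on rational homology $3$-spheres obtained by filling a hyperbolic $3$-manifold $X$ whose boundary has genus at least two. Under hypotheses on $X$ alone, a sufficiently complicated filling has such a foliation as soon as the linking matrix it induces on $H_1(X)$ has two large eigenvalues. For the sufficiently complicated integer homology sphere fillings of $X$, this proves the Ozsv\'ath--Szab\'o conjecture and the L-space conjecture outside a set of linking matrices of density zero.
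\end{abstract}

\maketitle

All $3$-manifolds in this paper are compact and oriented. Foliations have smooth leaves and continuous tangent plane fields.

A $\Q$-homology $3$-sphere $Y$ is an {\it L-space} if $\widehat{HF}(Y)$ has rank $|H_1(Y)|$. The {\it L-space conjecture} \cite{BGW}, \cite{Ju} asserts that for irreducible $Y$, three properties coincide: $Y$ is not an L-space, $\pi_1(Y)$ is left-orderable, and $Y$ has a co-oriented taut foliation. Almost every irreducible $\Z$-homology $3$-sphere is expected to have all three.

\begin{conj}[Ozsv\'ath--Szab\'o]\label{os}
The only irreducible $\Z$-homology $3$-spheres which are L-spaces are $S^3$ and $\Sigma(2,3,5)$.
\end{conj}

Much of what is known depends on cutting along a torus.
\begin{itemize}
\item Boileau and Boyer found taut foliations on all aspherical graph manifold $\Z$-homology $3$-spheres \cite{BB}. The L-space conjecture holds for graph manifolds \cite{BC}, \cite{HRRW}.

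\item Irreducible toroidal $\Z$-homology $3$-spheres are not L-spaces \cite{Ef}, \cite{HRW} and have left-orderable fundamental groups \cite{BGH}.

\item Gabai constructed taut foliations on irreducible manifolds with positive first Betti number \cite{Ga1}. Roberts \cite{Ro} and Li and Roberts \cite{LR} showed that a knot exterior also has foliated Dehn fillings at all slopes near the longitude. Massoni and Zung study the multislopes realised by foliations transverse to a given flow \cite{MZ}.
\end{itemize}

We consider fillings along a surface of higher genus. Their hyperbolicity was studied by Lackenby \cite{La}. A slope near the longitude of a knot is one for which the filled manifold contains a fixed curve with a large self-linking number, and it is this condition that we generalise. The new difficulty is that homological data no longer determine the filling: they are blind to the Torelli group.

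Let $X$ be a {\it $\Q$-homology handlebody} of genus $g\geq 2$. This means that $\bd X$ is connected of genus $g$ and $H_1(X;\Q)\cong\Q^g$. Fix disjoint oriented simple closed curves $K_1,\dots,K_g$ on $\bd X$ which form a basis of $H_1(X;\Q)$.

A {\it filling} of $X$ is an irreducible $\Q$-homology $3$-sphere $Y=X\cup_{\bd X}W$. The main case is that $W$ is a handlebody, but we do not assume this.

The {\it linking matrix} of $Y$ is the symmetric matrix $G(Y)=(\mathrm{lk}_Y(K_i,K_j^-))$, where $K_j^-$ is $K_j$ pushed into $X$.

A {\it meridian of $W$} is an essential simple closed curve on $\bd X$ which bounds a disc in $W$. The {\it depth} of $Y$ is the least distance from $K_1$ to a meridian of $W$ in the curve graph of $\bd X$. It is infinite if there is no meridian.

We call $X$ {\it admissible} if it is hyperbolic with totally geodesic boundary and
\begin{itemize}
\item[(A1)] $\pi_1(X)$ does not map onto the free group of rank two;
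\item[(A2)] there is a $c>0$ such that the genera of the components of any properly embedded oriented surface $F$ sum to at least $c\|[F]\|$, for a fixed norm on $H_2(X,\bd X;\R)$;
\item[(A3)] each null-homologous essential surface with non-empty boundary, connected or not, has Euler characteristic at most $1-g$.
\end{itemize}
Condition (A3) is automatic when $g=2$, and we construct infinitely many admissible $\Z$-homology handlebodies of genus two in Proposition \ref{examples}. We do not construct examples of higher genus.

\begin{thm}\label{main}
For each admissible $X$ there is a constant $C$ with the following property. If a filling $Y$ of $X$ has depth at least $C$, and $G(Y)$ has two eigenvalues of absolute value at least $C$, counted with multiplicity, then $Y$ admits a co-oriented taut foliation.
\end{thm}

\begin{cor}\label{consequences}
Let $X$, $C$ and $Y$ be as in Theorem \ref{main}. Then

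$(1)$ $Y$ is not an L-space.

$(2)$ If $Y$ is a $\Z$-homology $3$-sphere, then $\pi_1(Y)$ is left-orderable.

\noindent Consequently there is a set of integral symmetric $g\times g$ matrices of density one such that Conjecture \ref{os} and the L-space conjecture hold for every $\Z$-homology $3$-sphere filling of $X$ of depth at least $C$ whose linking matrix lies in this set.
\end{cor}

\begin{proof}
Part (1) is \cite[Theorem 1.4]{OS}, as extended to our foliations in \cite{Bo} and \cite{KR}. Part (2) follows from \cite[Corollary 7.6]{CD} if $Y$ is atoroidal and from \cite{BGH} if it is toroidal. The matrices excluded by Theorem \ref{main} lie within bounded distance of the $g$-dimensional cone of matrices of rank at most one. They therefore account for $O(N^g)$ of the $(2N+1)^{g(g+1)/2}$ integral symmetric matrices with entries in $[-N,N]$.
\end{proof}

Theorem \ref{main} follows from a statement about sequences, which also applies to many sequences with a single large eigenvalue. Call a real vector or cohomology class {\it irrational} if it is not a real multiple of a rational one.

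\begin{thm}\label{sequence}
Let $Y_n$ be fillings of an admissible $X$ whose depths tend to infinity. Suppose that there are non-zero $d_n\in\R^g$ such that $|d_n|=o(|G(Y_n)d_n|)$ and $G(Y_n)d_n/|G(Y_n)d_n|$ converges to an irrational vector. Then $Y_n$ admits a co-oriented taut foliation for all large $n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{sequence}]
Suppose that $Y_n$ is a counterexample for $C=n$. After passing to a subsequence, the planes $E_n$ spanned by two orthogonal eigenvectors with eigenvalues of absolute value at least $n$ converge to a plane $E$. Choose an irrational unit vector $u\in E$ and vectors $d_n\in E_n$ with $G(Y_n)d_n\to u$. Then $d_n\to0$, and Theorem \ref{sequence} gives a contradiction.
\end{proof}

These results do not settle Conjecture \ref{os}. In particular, they say nothing about fillings with a bounded linking matrix, nor about the case that $X$ is itself a handlebody.

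\begin{que}
Does Theorem \ref{main} remain true if only one eigenvalue is assumed large?
\end{que}

The idea of the proof is as follows. The cycle $\sum d_{n,j}K_j$ has a Seifert surface which crosses $X$ in far more sheets than the cycle has strands. We move the boundary of this surface into a region $U$ where the sheets are parallel and have positive genus. We then simplify the surface until its complement is a taut sutured manifold. Each simplification uses up one sheet of $U$, and the main estimate shows that the process stops before $U$ is exhausted. Gabai's theorem foliates the complement, and the holonomy left around $U$ is absorbed as a commutator. This last device is due to Gabai \cite{Ga2}, and simplification through disjoint surfaces is in the spirit of \cite{ST}.

Section \ref{sec:examples} constructs admissible manifolds. Section \ref{sec:surfaces} contains preliminaries on surfaces, and the main estimate is proven in \S\ref{sec:pairs}. The region $U$ is found in \S\ref{sec:laminations}. Theorem \ref{sequence} is proven in \S\ref{sec:existence}.

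\section{Admissible homology handlebodies}\label{sec:examples}

\begin{prop}\label{examples}
There are infinitely many admissible $\Z$-homology handlebodies of genus two.
\end{prop}

\begin{proof}
Jaco found a genus two handlebody in $S^3$ whose exterior $X_0$ satisfies (A1) (\cite{Ja}; see also \cite{BF}). Let $K$ be a null-homotopic knot in $X_0$ with meridian $\mu$ and preferred longitude $\lambda$. For $n\geq2$, the result $X_1$ of $1/n$ surgery on $K$ is again a $\Z$-homology handlebody. We make two observations about it.

First, $X_1$ satisfies (A1). Given a homomorphism from $\pi_1(X_1)$ to a free group, let $z$ be the image of $\lambda$. As $\lambda$ lies in the normal closure of $\mu=\lambda^{-n}$, the element $z$ lies in the normal closure of $z^n$. The lower central series of a free group has trivial intersection and torsion-free quotients, so $z=1$. Thus the restriction of the homomorphism to $\pi_1(X_0\setminus K)$ factors through $\pi_1(X_0)$.

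Second, let $b=(b_1,b_2)\in H^1(X_0)$ be non-zero and twist the coefficients $\Lambda=\Q[t^{\pm1}]$ by $b$. Equivariant intersection with a null-homotopy of $K$ gives a splitting $H_1(X_0\setminus K;\Lambda)\cong H_1(X_0;\Lambda)\oplus\Lambda\mu$ in which $\lambda=f\mu$, where $f$ is the equivariant self-linking of $K$. Hence
$$H_1(X_1;\Lambda)\cong H_1(X_0;\Lambda)\oplus\Lambda/(1+nf),$$
and the image of $H_1(\bd X_1;\Lambda)$ lies in the first summand.

Now obtain $K$ from a small unknot by making two clasps along loops which represent a basis of $H_1(X_0)$, so that $f=t^{b_1}+t^{-b_1}+t^{b_2}+t^{-b_2}-4$. Take $n=2$. By Myers \cite{My}, $X_1$ contains a null-homotopic knot whose exterior is irreducible, $\bd$-irreducible, atoroidal and acylindrical. Thurston's Dehn surgery theorem, applied to the double, shows that $1/m$ surgery on this knot yields infinitely many hyperbolic manifolds $X$ with totally geodesic boundary as $m\to\infty$. Both observations apply to the second surgery. So $X$ satisfies (A1), and $H_1(X;\Lambda)$ has a torsion submodule $T\cong\Lambda/(1+2f)$, of dimension $2\max|b_i|$ over $\Q$, which meets the image of $H_1(\bd X;\Lambda)$ trivially.

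Let $F$ be a surface dual to $b$ whose genera sum to $h$. By the Mayer--Vietoris sequence, $T$ lies in the cokernel of $H_1(F)\otimes\Lambda\to H_1(X\setminus F)\otimes\Lambda$. It injects into the quotient of this cokernel by the image of $H_1(\bd X\setminus F)\otimes\Lambda$. The components of $\bd F$ contribute trivial relations to that quotient, which therefore has a presentation with $2h$ relations, each linear in $t$. Its torsion submodule has dimension at most $2h$. Thus $h\geq\max|b_i|$, which proves (A2).
\end{proof}

From now on $X$ is admissible.

\section{Sums of surfaces and co-oriented branched surfaces}\label{sec:surfaces}

A {\it surface} will be compact, properly embedded, co-oriented, possibly disconnected, and {\it without sphere components}. If an operation produces spheres, we discard them and account for the loss in $\chi$. Multicurves are co-oriented and may have inessential components. We write $+$ for the oriented cut-and-paste sum. When a surface or multicurve is carried by a co-oriented branched surface or train track, the co-orientations are understood to agree.

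\begin{lemma}\label{sum}
Let $M$ be a $3$-manifold.

$(1)$ If $S,T\subset M$ are surfaces with transverse boundaries, there is a surface $S\oplus T$ with boundary $\bd S+\bd T$ and $\chi(S\oplus T)\geq\chi(S)+\chi(T)$.

$(2)$ Given curves $c_1,\dots,c_r$ in general position on $\bd M$, there is a constant $\kappa$ such that any sum $\sum n_ic_i$ with $n_i\geq0$ which vanishes in $H_1(M)$ bounds a surface with $\chi\geq-\kappa\sum n_i$.
\end{lemma}

\begin{proof}
If a closed curve of $S\cap T$ bounds a disc in one of the two surfaces, surger the other along an innermost such disc. This adds $2$ to $\chi$ and creates at most one sphere, which we discard. When no such curves remain, take the oriented sum. It has no sphere component, since an innermost piece of a sphere would be a disc of the kind just removed. This proves (1). For (2), the vectors $(n_i)$ in question form a finitely generated monoid. Choose a surface for each generator and apply (1).
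\end{proof}

\begin{lemma}\label{weights}
Let $B$ be a co-oriented branched surface in $X$ or a co-oriented train track in $\bd X$. There is a constant $\kappa$ such that each system $w$ of non-negative integral weights on $B$ is a sum $w_0+w_1$ of two such systems, with $w_0$ null-homologous and $|w_1|\leq\kappa(1+\|[w]\|)$. The surface or multicurve given by $w_0$ is a disjoint union of null-homologous ones, each meeting every fibre of $N(B)$ at most once.
\end{lemma}

\begin{proof}
The null-homologous real weights form a polyhedral cone with finitely many integral generators $e_j$. By Hoffman's error bound for linear inequalities, $w$ lies within some distance $r=O(\|[w]\|)$ of a point $\sum t_je_j$ of this cone. Take $w_0=\sum\max(\lfloor t_j-r\rfloor,0)\,e_j$. For the last assertion, the complement of the surface or multicurve given by $w_0$ has an integer-valued height function which increases by one across each component. Group the components according to height.
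\end{proof}

We use the following theorem of Floyd and Oertel \cite{FO}, \cite{Oe}. An irreducible, $\bd$-irreducible $3$-manifold contains finitely many incompressible branched surfaces without Reeb components such that each essential surface is carried with positive weights by one of them. These branched surfaces carry no spheres or discs, and everything they carry is $\pi_1$-injective and $\bd$-injective. Their boundary train tracks have no complementary smooth discs or monogons, and so carry no inessential curves.

Let $X^+=X\cup(\bd X\times[0,1])$, with $\bd X=\bd X\times0$. We regard $X^+$ as a submanifold of each filling. A link $L$ in the interior of $X^+$ is {\it reduced} if it misses $\bd X$ and, subject to this, has as few components in $X$ as its isotopy class allows.

\begin{lemma}\label{reduced}
If $L$ is reduced, then $Z=X\setminus\mathrm{int}\,N(L)$ is irreducible and $\bd$-irreducible, and no essential annulus in $Z$ meets $\bd X$.
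\end{lemma}

\begin{proof}
A reducing sphere, or a compressing disc for a torus of $\bd Z$, yields a ball in $X$ which contains a component of $L$ and whose boundary misses $L$. The ball can be moved out of $X$. An essential annulus with both ends on $\bd X$ is boundary-parallel in $X$, and the solid torus it cuts off contains a component of $L$. If an essential annulus joins $\bd X$ to $\bd N(L_i)$, then the frontier of a neighbourhood of its union with $N(L_i)$ is boundary-parallel in $X$ and cuts off a solid torus containing $L_i$. In both cases the solid torus can be pushed out of $X$.
\end{proof}

\begin{prop}\label{normal}
Let $L$ be a reduced link, possibly empty. There is a finite set of co-oriented train tracks on $\bd X$, carrying no inessential curves, with the following property. Let $Y$ be either $X^+$ or a filling of sufficiently large depth. Let $S_0$ be a surface in $Y\setminus\mathrm{int}\,N(L)$ which meets each torus of $\bd N(L)$ in coherently oriented essential curves. Then there is a surface $S$ with $\bd S=\bd S_0$ and $\chi(S)\geq\chi(S_0)$ such that $S\cap\bd X$ is carried by one of the tracks.

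If $L$ is empty, we can also take $S\cap X$ to be carried by a member of a fixed finite set $\mathcal B$ of co-oriented branched surfaces in $X$. These carry only essential surfaces, and their boundaries are among the tracks.
\end{prop}

\begin{proof}
Let $Z$ be as in Lemma \ref{reduced}. Consider the surfaces with boundary $\bd S_0$ which have maximal Euler characteristic and no closed components. They are incompressible. Choose $S$ among them so that $(\chi_-(S\cap Z),|S\cap\bd X|)$ is lexicographically least, where $\chi_-$ is Thurston's complexity.

Then $F=S\cap Z$ is essential. Indeed, a compression of $F$ could be removed by exchanging discs. A disc component, or a $\bd$-compression towards $\bd X$, could be removed by an isotopy. A $\bd$-compression of an incompressible surface towards a torus requires two oppositely oriented boundary curves. Hence $F$ is carried with positive weights by one of the Floyd--Oertel branched surfaces $B$ of $Z$.

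Measure the length of a curve carried by $\bd B$ by its total weight. Each fundamental solution of the branch equations of $B$ has $\chi\leq0$, and by Lemma \ref{reduced} the inequality is strict if it meets $\bd X$. So there is a $c>0$ such that each non-negative integral solution $H$ satisfies
\begin{equation}\label{length}
-\chi(H)\geq c\cdot\mathrm{length}(H\cap\bd X).
\end{equation}
If $L$ is empty then all fundamental solutions have $\chi<0$, and we may replace the length by the total weight of $H$. Let $\ell$ be the least length of a meridian of $W$ carried by $\bd B$, with $\ell=\infty$ if there is none or if $Y=X^+$. For large depth, $c\ell\geq2$.

We claim that a disc in $S$ bounded by a component of $S\cap\bd X$ lies outside the interior of $X$, so that its boundary is a meridian of $W$. If not, it contains an innermost component $Q$ of $F$. This is planar with $k+1$ boundary curves, where $k\geq1$, and $k$ of them are meridians of $W$. Then \eqref{length} gives $k-1\geq ck\ell$, which is false.

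Thicken $F$ so that it contains the horizontal boundary of $N(B)$. Its complement in $N(B)$ is an $I$-bundle. Call a component of this bundle {\it reversing} if the co-orientation of $F$ points into it at both ends of each fibre, or out of it at both ends. Let $P$ be the base of the union of the reversing components. The weights of $P$ solve one of finitely many inhomogeneous versions of the branch equations. They are therefore the sum of a bounded vector and a non-negative integral solution of the branch equations. Writing $\lambda$ for the length of $P\cap\bd X$, we obtain
\begin{equation}\label{lower}
-\chi(P)\geq c\lambda-O(1).
\end{equation}

Remove an open collar of $\bd P$ from $P$, and consider the $I$-bundle over what remains. Replace its horizontal boundary, which lies in $S$, by its vertical boundary. This respects co-orientations, preserves $\bd S$, and adds $-2\chi(P)$ to $\chi(S)$. Each sphere it creates contains a disc of $S$ adjacent to a new annulus. Boundedly many of the new annuli come from components of $\bd P$ which meet the vertical boundary of $N(B)$. None comes from a component lying in $\bd N(L)$, by coherence. The others come from closed curves of $P\cap\bd X$, and by the claim at most $\lambda/\ell$ of these are adjacent to a disc. The maximality of $\chi(S)$ now gives
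$$-\chi(P)\leq\lambda/\ell+O(1).$$
With \eqref{lower}, this bounds $\lambda$ and $-\chi(P)$. If $L$ is empty, it also bounds the total weight of $P$.

Split $B\cap\bd X$ along the reversing components. As $\lambda$ is bounded, there are finitely many possible results. Each fibre of the resulting track meets $F$ coherently, so the track is co-oriented. If $L$ is empty, split $B$ itself to obtain $\mathcal B$.
\end{proof}

\section{Seifert surfaces cut along $\bd X$}\label{sec:pairs}

Let $Y_n=X\cup W_n$ and $d_n$ be as in Theorem \ref{sequence}. It suffices to foliate infinitely many members of any such sequence, so we pass to subsequences freely. After perturbing and rescaling $d_n$, we may assume that $d_n\in n!\,\Z^g$ and that the multicurve
$$D_n=\sum_j d_{n,j}K_j\subset\bd X$$
is null-homologous in $Y_n$. Set $A_n=|G(Y_n)d_n|$. Linking with $D_n$ defines a class $a_n\in H^1(X)\cong H_2(X,\bd X)$, and $a_n/A_n$ converges to an irrational class $u$.

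We usually omit the index $n$ from surfaces and multicurves. A sequence of multicurves is {\it small} if its terms are sums of $o(A_n)$ parallel copies of curves from a fixed finite family in general position. Thus $D_n$ is small. By Lemma \ref{sum}(2), a small null-homologous multicurve on the boundary of a fixed manifold bounds a surface with $\chi\geq-o(A_n)$. We call such surfaces small too.

A surface in $X$ or $W_n$ co-orients its boundary on $\bd X$. We orient co-oriented curves on $\bd X$ as boundaries of surfaces in $W_n$.

\begin{lemma}\label{discs}
Let $\tau$ be a co-oriented train track on $\bd X$ which carries no inessential curve. Let $C$ be carried by $\tau$, with $\|[C]\|=O(A_n)$ in $H_1(\bd X)$, and let $E$ be small. Then only $o(A_n)$ components of $C+E$ bound discs in $W_n$.
\end{lemma}

\begin{proof}
We may assume that $E$ meets $N(\tau)$ in fibres. Only $o(A_n)$ components of $C+E$ leave $N(\tau)$. The others are carried by $\tau$, so they are essential and fall into at most $3g-3$ isotopy classes. If the lemma fails, then along a subsequence $C+E$ contains $\epsilon A_n$ parallel copies of a meridian $m$ of $W_n$, for a fixed $\epsilon>0$.

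Write the weights of $C$ as $w_0+w_1$ using Lemma \ref{weights}. If $w_0=0$, let $c=K_1$. Otherwise let $c$ be a component of the multicurve given by $w_0$. In either case $c$ is essential and belongs to a fixed finite set.

In either case $c$ can be placed so as to meet $C$ in $O(A_n)$ points. This is clear if $w_0=0$. If not, stack the strands of each of the two multicurves at unit spacing in each branch. At a switch their heights change by amounts which differ by $O(|w_1|)=O(A_n)$, and $c$ passes through boundedly many switches.

Hence $\epsilon A_n\,i(m,c)=O(A_n)$. This bounds the distance from $m$ to $K_1$ in the curve graph, contrary to the hypothesis on depths.
\end{proof}

\begin{lemma}\label{transfer}
Let $R\subset W_n$ be a surface whose boundary is a multicurve $C+E$ as in Lemma \ref{discs}. Let $Q\subset\bd X\times[0,1]$ be a surface with boundary $\bd R$ at level $1$ and $C'$ at level $0$. Then $C'$ bounds a surface $R'\subset W_n$ with $\chi(R')\geq\chi(R)+\chi(Q)-o(A_n)$.
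\end{lemma}

\begin{proof}
Attach $\bd X\times[0,1]$ to $W_n$ and form $R\cup Q$. A sphere component meets $\bd R$, and an innermost curve of intersection bounds a disc in $W_n$ or in the collar. In both cases it bounds a disc in $W_n$. So there are $o(A_n)$ spheres to discard.
\end{proof}

A {\it Seifert pair} $(F,R)$ consists of a surface $F$ carried by a member of $\mathcal B$ and a surface $R\subset W_n$ with
$$\bd R=\bd F+D_n.$$
Together $F$ and $R$ give a $2$-chain bounded by $D_n$, so $[F]=a_n$. Seifert pairs exist, since Proposition \ref{normal}, with $Y=X^+$ and $L$ empty, shows that $a_n$ is carried by a member of $\mathcal B$. Set
$$\chi_n=\sup\{\chi(F)+\chi(R):(F,R)\hbox{ is a Seifert pair in }Y_n\}.$$

\begin{prop}\label{bounded}
For large $n$, $\chi_n$ is finite and there is a Seifert pair $(F,R)$ such that $F$ has weights $O(A_n)$ and $\chi(F)+\chi(R)\geq\chi_n-o(A_n)$.
\end{prop}

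\begin{proof}
Take any sequence of Seifert pairs $(F,R)$ and write $F=F_0+F_1$ using Lemma \ref{weights}. Let $F'$ be one of the null-homologous surfaces which make up $F_0$. If $\bd F'$ is non-empty, it divides $\bd X$ into two subsurfaces, one of which has $\chi\geq1-g$. By (A3), $\bd F'$ therefore bounds a surface in a collar of $\bd X$ with Euler characteristic at least $\chi(F')$. If $F'$ is closed, the empty surface has this property.

Applying $\oplus$ to all these surfaces, $\bd F_1\times[0,1]$ and $D_n\times[0,1]$, we obtain a surface $Q$ running from $\bd F+D_n$ to $\bd F_1+D_n$ with $\chi(Q)\geq\chi(F_0)$. Lemma \ref{transfer} gives a Seifert pair $(F_1,R_1)$ with
$$\chi(F_1)+\chi(R_1)\geq\chi(F)+\chi(R)-o(A_n).$$
The weights of $F_1$ are $O(A_n)$, so the left side is at most $|\bd R_1|=O(A_n)$. Since the original sequence was arbitrary, both assertions follow.
\end{proof}

The next proposition is the main estimate. It says that little can be gained by moving the boundary $D_n$ to a fixed link in $X$, whatever the manifolds $W_n$ may be.

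\begin{prop}\label{estimate}
Fix a framed oriented link $L=\bigcup L_i$ in $X$. Let $S$ be a surface in $Y_n\setminus\mathrm{int}\,N(L)$ which meets $\bd N(L_i)$ in coherently oriented parallel curves of total class $m_i\mu_i+k_i\lambda_i$. Suppose that $k_i=o(A_n)$, that $|m_i|/A_n$ is bounded away from zero, and that $\sum k_i[L_i]=[D_n]$ in $H_1(X)$. Then
$$\chi(S)+\sum|m_i|\leq\chi_n+o(A_n).$$
\end{prop}

\begin{proof}
After a fixed isotopy of $X^+$, the link $L$ is reduced. By Proposition \ref{normal} we may assume that $C=S\cap\bd X$ is carried by one of finitely many tracks to which Lemma \ref{discs} applies.

Choose a small multicurve $D'$ on $\bd X$ which is homologous in $\bd X\times[0,1]$ to the part of $\sum k_iL_i$ lying there. Choose a small multicurve $D''$ with $[D'']=[D']-[D_n]$ in $H_1(\bd X)$. There are small surfaces $T'$ in $(\bd X\times[0,1])\setminus\mathrm{int}\,N(L)$ and $T''$ in $X\setminus\mathrm{int}\,N(L)$ with the following boundaries. They miss $\bd X^+$, they meet $\bd X$ in $D'$ and $D''$ respectively, and they meet each $\bd N(L_i)$ in parallel curves of class $m_i'\mu_i-k_i\lambda_i$ with $m_i'=o(A_n)$.

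Form $(S\cap W_n)\oplus T'$ and $(S\cap X)\oplus T''$, with the curves on $\bd N(L)$ in minimal position. The resulting boundary on $\bd N(L_i)$ consists of at least $|m_i|-o(A_n)$ copies of $\pm\mu_i$, all but $o(A_n)$ of which have the same orientation. Cap them off with discs. A sphere so created has algebraic intersection zero with each $L_i$, so there are only $o(A_n)$ spheres to discard. We obtain surfaces $\hat R\subset W_n$ and $\hat F\subset X$ with
$$\bd\hat R=C+D',\qquad\bd\hat F=C+D'',\qquad\chi(\hat F)+\chi(\hat R)\geq\chi(S)+\sum|m_i|-o(A_n).$$
As for Seifert pairs, $[\hat F]=a_n$. In particular $\|[C]\|=O(A_n)$.

Let $J\subset\bd X\times[0,1]$ be a small surface running from $D'$ to $D''+D_n$. Apply Lemma \ref{transfer} with $Q=(C\times[0,1])\oplus J$. This replaces $\hat R$ by a surface with boundary $\bd\hat F+D_n$, at a cost of $o(A_n)$.

Next identify $X$ with $X^+$ and apply Proposition \ref{normal} to $\hat F$, with the empty link. We obtain a surface $F$ carried by a member of $\mathcal B$ and a surface $P\subset\bd X\times[0,1]$ running from $\bd\hat F$ to $\bd F$, with $\chi(F)+\chi(P)\geq\chi(\hat F)$. A second application of Lemma \ref{transfer}, with $Q=P\oplus(D_n\times[0,1])$, gives a Seifert pair $(F,R)$ such that
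$$\chi_n\geq\chi(F)+\chi(R)\geq\chi(\hat F)+\chi(\hat R)-o(A_n).\qedhere$$
\end{proof}

\section{Handles and loops in irrational measured laminations}\label{sec:laminations}

Let $B\subset X$ be a co-oriented branched surface with positive real weights. Give each fibre of $N(B)$ the length prescribed by its weight. The complement $N^\circ$ of the horizontal and vertical boundary of $N(B)$ then has a foliation defined by a non-singular closed $1$-form $\omega$. The periods of $\omega$ are given by the class of the weights in $H^1(X;\R)$.

By Imanishi's theorem \cite[Theorem 3.1]{GLP}, the removal of finitely many singular leaves, each meeting every fibre in a finite set, divides $N^\circ$ into finitely many open pieces. Each piece is either a product family of compact leaves or is {\it minimal}, in the sense that all its leaves are dense in it. A minimal piece $\Omega$ is itself the open fibred neighbourhood of a co-oriented branched surface $B_\Omega$ with positive weights. Its periods are not discrete, so its class $u_\Omega\in H^1(X;\R)$ is irrational.

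\begin{lemma}\label{onto}
If the class of the weights on $B$ is irrational, there is a minimal piece $\Omega$. For any minimal piece, $H_1(\Omega;\Q)\to H_1(X;\Q)$ is onto.
\end{lemma}

\begin{proof}
Two disjoint connected surfaces with linearly independent classes have connected complement, and so define an epimorphism onto a free group of rank two. By (A1), disjoint connected surfaces in $X$ have proportional classes. Thus if all pieces were product families, the class of the weights would not be irrational.

Suppose that a non-zero $b\in H^1(X)$ vanishes on $\Omega$. Then $b$ is dual to a surface disjoint from $B_\Omega$, so the class of each surface carried by $B_\Omega$ is a multiple of $b$. Approximating the weights by rational ones, we find that $u_\Omega$ is a multiple of $b$, a contradiction.
\end{proof}

\begin{lemma}\label{genus}
Each leaf of a minimal piece $\Omega$ contains compact connected subsurfaces of arbitrarily large genus.
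\end{lemma}

\begin{proof}
A one-holed torus in a leaf has a product neighbourhood, which every leaf crosses infinitely often. So it suffices to show that some leaf is not planar. Suppose that all are planar.

Fix a cell decomposition of $B_\Omega$ compatible with its sectors, and let $w$ denote its weights. The $2$-cells of the leaves correspond to the points of the intervals $I_\sigma=(0,w(\sigma))$, one interval for each $2$-cell $\sigma$ of $B_\Omega$. Adjacent cells are related by finitely many translations, with lengths in the group $\Gamma\subset\R$ generated by the weights. If $\xi$ belongs to a basis of $\Gamma$, the free abelian group $\Gamma/\Z\xi$ acts freely on $\R/\Z\xi$. Given $\epsilon>0$, the Rokhlin lemma for this action \cite{KW} provides a set $E\subset\bigsqcup I_\sigma$ of measure less than $\epsilon$ whose removal cuts the leaves into pieces with at most $r=r(\epsilon)$ cells. We may take $E$ to be a finite union of intervals: approximate it by such a union, and then add the points whose pieces have more than $r$ cells.

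Choose rational weights $w'$, close to $w$, which satisfy every integral linear relation satisfied by $w$. Let $F$ be the surface with weights $kw'$, for $k$ large and sufficiently divisible, and regard its cells as points spaced $1/k$ apart in the intervals. If $w'$ is close enough to $w$, then an edge path of length at most $2r+2$ closes up for $w'$ exactly when it does for $w$. Remove from $F$ the cells which lie in $E$. Also remove those from which a path of length at most $r+1$ comes close to an endpoint of $E$ or of the domain of a translation. In all, $O(\epsilon k)$ cells are removed, with a constant independent of $\epsilon$. Each remaining piece is a copy of a piece of a leaf, and so is planar. Hence the genera of the components of $F$ sum to $O(\epsilon k)$. But $[F]/k$ is close to $u_\Omega\neq0$. For small $\epsilon$ this contradicts (A2).
\end{proof}

\begin{prop}\label{apparatus}
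If the class of the weights on $B$ is irrational, then the interior of $N^\circ$ contains the following.

$(1)$ A foliated product $H\times J$, where $H$ has genus two and one boundary component, and $J$ is a compact interval. The map $H_1(H;\Q)\to H_1(X;\Q)$ is zero.

$(2)$ Disjoint embedded arcs $\alpha_1,\dots,\alpha_g$, each lying in a leaf. The arc $\alpha_i$ meets $H\times J$ only in its endpoints $(p,s_i)$ and $(p,t_i)$. Here $p\in\bd H$, $s_i<t_i$, and the intervals $[s_i,t_i]$ are disjoint and interior to $J$.

\noindent The loops $\gamma_i=\alpha_i\cup(p\times[s_i,t_i])$ form a basis of $H_1(X;\Q)$, and they have linking number zero in $X$ with each curve in the interior of $H\times J$.
\end{prop}

\begin{proof}
We use the following fact twice. Given $k$ rational cohomology classes on a surface of genus $h$ with one boundary component, they all vanish on some boundary connected summand of genus $h-k$. This follows by induction, since a primitive class is dual to a non-separating curve.

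Let $\Omega$ be a minimal piece. By Lemma \ref{genus} and this fact, $\Omega$ contains a foliated product $H_0\times J$ in which $H_0$ has genus $g+2$, one boundary component, and trivial image in $H_1(X;\Q)$. Choose $p\in\bd H_0$, disjoint open intervals $J_1,\dots,J_g\subset J$, and a leaf $\Lambda$ of $\Omega$ which misses $H_0\times\bd J$. The surface $\Lambda'$ obtained from $\Lambda$ by deleting the interiors of the copies of $H_0$ is connected.

Fix $i$. A loop in $\Omega$ is homotopic to a concatenation of paths in leaves and short segments of fibres. By minimality, each short segment can be slid along the leaves into $p\times J_i$. Each path in a leaf can then be slid into the dense leaf $\Lambda$. Modulo the homology of the copies of $H_0$, a path in $\Lambda$ with ends in $p\times J_i$ is homologous to a sum of properly embedded arcs in $\Lambda'$, each joining two distinct points of $p\times J_i$. Close such arcs up along $p\times J_i$. By Lemma \ref{onto}, the resulting loops span $H_1(X;\Q)$.

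We can therefore choose one arc $\alpha_i$ for each $i$ so that the $\gamma_i$ form a basis. Sliding the arcs into distinct nearby leaves makes them disjoint. Finally, linking with the $\gamma_i$ defines $g$ rational cohomology classes on the interior of $H_0\times J$. Take $H$ to be a genus two boundary connected summand of $H_0$ on which they vanish, and whose boundary contains a neighbourhood of $p$ in $\bd H_0$.
\end{proof}

\section{Existence of taut foliations on generalised Dehn fillings}\label{sec:existence}

\begin{proof}[Proof of Theorem \ref{sequence}]
Let $(F,R)$ be the Seifert pairs of Proposition \ref{bounded}. We may assume that the surfaces $F$ are carried by a single member of $\mathcal B$ and that their weights, divided by $A_n$, converge. The limit has the irrational class $u$. Let $B$ be its support, and apply Proposition \ref{apparatus}. Orient each $\gamma_i$ so that $u(\gamma_i)=t_i-s_i>0$.

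Call $H\times J$ the {\it column}. Thicken each $\alpha_i$ to a thin foliated box, or {\it band}, attached to $\bd H\times J$ at its two ends. Let $U$ be the union of the column and the bands. Its boundary consists of the tops and bottoms of these pieces, together with a {\it vertical} part $\bd_vU$ which is a union of segments of fibres.

There are two closed curves $\ell_i^\pm$ on $\bd_vU$ of the following form. Each runs along the middle of one of the two vertical sides of the $i$th band, and then once around $\bd H\times J$, passing from one of the levels $s_i,t_i$ to the other. We take them to be transverse both to the fibres and to the leaves. Co-orient them by the fibres and orient them as boundaries of surfaces outside $U$. Then, with a suitable choice of labels, $[\ell_i^\pm]=\pm[\gamma_i]$ in $H_1(X)$. Curves with different indices $i$ are disjoint.

Since $d_n\in n!\,\Z^g$, we may pass to a subsequence and fix $\ell_i\in\{\ell_i^+,\ell_i^-\}$ so that
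$$[D_n]=\sum k_i[\ell_i]\ \hbox{ in }H_1(X),\qquad k_i\in\Z,\quad0\leq k_i=O(|d_n|).$$
Let $L_i$ be $\ell_i$ pushed slightly into $U$, and let $L=\bigcup L_i$.

\begin{claim}\label{start}
For large $n$ there is a surface $S_0\subset Y_n\setminus\mathrm{int}\,N(L)$ which satisfies the hypotheses of Proposition \ref{estimate} and has the following properties.

$(1)$ $\chi(S_0)+\sum|m_i|\geq\chi_n-o(A_n)$.

$(2)$ $S_0\cap U$ is the oriented sum, outside $N(L)$, of a family of coherently co-oriented horizontal sheets and of $k_i$ parallel annuli from $\ell_i$ to $L_i$ for each $i$. The sheets meet the column in copies of $H$ and the bands in rectangles. They include the tops and bottoms, and $(t+o(1))A_n$ of them cross a fibre segment of length $t$.

$(3)$ Each component of $S_0$ meets $U$.
\end{claim}

\begin{proof}
Fix a surface $E$ carried by $B$ whose weights are projectively so close to the limiting ones that $E\cdot\gamma_i>0$ for all $i$. Let $q=\lceil\kappa|d_n|\rceil$ for a large constant $\kappa$. Since $q=o(A_n)$, we can write $F=F'+qE$ with $F'$ carried by the same branched surface as $F$. The normalised weights of $F'$ have the same limit as those of $F$.

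Each curve in $H$ has zero intersection number with $F'$, so the sheets of $F'$ close up over $H$. Hence after a small isotopy, $F'$ meets $U$ in sheets as described in (2), transverse to the curves $\ell_i$ and $L_i$.

The multicurves $D_n+q\,\bd E$ and $\sum k_i\ell_i$ cobound a $2$-chain in $X$. Intersection with this chain defines a class $\theta\in H^1(\mathrm{int}\,U)$. On $H_1(H)$, the class $\theta$ is given up to sign by linking with $\sum k_i\ell_i$, so it vanishes there by Proposition \ref{apparatus}. Its value on $\gamma_i$ is
$$e_i=q\,(E\cdot\gamma_i)+O(|d_n|).$$
This is non-negative if $\kappa$ is large, and it is $o(A_n)$. Let $r_i=(s_i+t_i)/2$. Since the intervals $[s_i,t_i]$ are disjoint, $\theta$ is dual to $\sum e_i(H\times r_i)$. By Lemma \ref{sum}(2) there is therefore a small surface $T\subset X\setminus\mathrm{int}\,U$ which meets $\bd X$ in $D_n+q\,\bd E$ and meets $\bd U$ in $\sum k_i\ell_i+\sum e_i(\bd H\times r_i)$.

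Define $S_0$ in three parts. In $W_n$ it is $R$. In $X\setminus\mathrm{int}\,U$ it is the sum $\oplus$ of $T$ and the part of $F'$ outside $U$. In $U$, insert $e_i$ further copies of $H$ near the level $r_i$ among the sheets of $F'$, remove the interior of $N(L)$, and take the oriented sum with the annuli in (2). These annuli meet the sheets only in arcs running from $\bd_vU$ to $\bd N(L)$.

The three parts agree along their boundaries. The curves on $\bd N(L_i)$ are coherent and have class $m_i\mu_i+k_i\lambda_i$, where $|m_i|=(t_i-s_i+o(1))A_n$ is the number of discs removed. Thus (1) holds before spheres are discarded.

Each component of $S_0\cap U$ either meets $\bd N(L)$ or contains a copy of $H$. So a sphere component misses $U$, and must then meet $\bd X$. An innermost curve of intersection bounds a disc in $W_n$, because $\bd X$ is incompressible in $X$. By Lemma \ref{discs} there are $o(A_n)$ spheres. Discarding all the closed components which miss $U$ therefore preserves (1) and gives (3).
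\end{proof}

Let $U_k$ be obtained from $U$ by lowering the top of the column and the top of each band by $k$ sheets. There is an $\epsilon>0$ such that for $k\leq\epsilon A_n$, the region $U_k$ is still a column with $g$ bands attached, and contains $N(L)$ and the annuli. Say that a surface $S\subset Y_n\setminus\mathrm{int}\,N(L)$ is {\it $k$-adapted} if $S\cap U_k=S_0\cap U_k$ and each component of $S$ meets $U_k$.

Given such an $S$, cut $Y_n\setminus\mathrm{int}\,U_k$ along $S$. The result is a sutured manifold $(M,\gamma)$. The curves $S\cap\bd_vU_k$ are transverse to the fibres and coherently co-oriented, and $\gamma$ consists of the annuli between consecutive curves. The rest of $\bd M$ is the union of two surfaces. One, $R^{\uparrow}$, consists of the positive side of $S\setminus U_k$ and the tops of $U_k$. The other, $R^{\downarrow}$, consists of the negative side and the bottoms. They have the same Euler characteristic.

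\begin{claim}\label{stop}
For large $n$ there are a $k\leq\epsilon A_n$ and a $k$-adapted surface for which $R^{\uparrow}$ has maximal Euler characteristic among the surfaces in $M$ with the same boundary.
\end{claim}

\begin{proof}
Suppose that $S_k$ is $k$-adapted, that $k+1\leq\epsilon A_n$, and that $R'\subset M$ is a surface with $\bd R'=\bd R^{\uparrow}$ and $\chi(R')>\chi(R^{\uparrow})$. We may assume that $R'$ has no closed components. Push $S_k$ slightly in the positive direction. The part of the resulting surface outside $U_k$ is a parallel copy of $R^{\uparrow}$, and we replace it by $R'$. The part inside $U_k$ has lost the top sheet of the column and of each band, so it is a parallel copy of $S_0\cap U_{k+1}$.

Each component of $S_0\cap U_{k+1}$ meets $\bd N(L)$ or contains a copy of $H$, so no spheres are created. After an isotopy we thus have a $(k+1)$-adapted surface $S_{k+1}$ with $\chi(S_{k+1})>\chi(S_k)$.

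Start with $S_0$ and repeat this operation. All the surfaces $S_k$ have the same boundary. By Proposition \ref{estimate} and Claim \ref{start}(1),
$$k\leq\chi(S_k)-\chi(S_0)\leq o(A_n).$$
So the process stops before $k$ reaches $\epsilon A_n-1$.
\end{proof}

Fix $n$, $k$ and $S$ as in Claim \ref{stop}. Then $R^{\downarrow}$ also has maximal Euler characteristic. A closed component of $R^{\uparrow}$ or $R^{\downarrow}$ would be a component of $S$ containing a copy of $H$, and deleting it would increase $\chi$. So neither surface has a closed component, and it follows that both are incompressible.

They also minimise $\chi_-$ in their class in $H_2(M,\gamma)$. Indeed, without increasing $\chi_-$, a competitor can be changed so as to meet each suture in one curve, and to have a disc component on each suture on which $R^{\uparrow}$ does. A smaller value of $\chi_-$ would then give a larger value of $\chi$. The same holds for $R^{\downarrow}$.

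Suppose first that $M$ is irreducible, so that $(M,\gamma)$ is taut. By Gabai \cite[Theorems 4.2 and 5.1]{Ga1}, $M$ has a co-oriented foliation which is tangent to $R^{\uparrow}\cup R^{\downarrow}$, is transverse to $\gamma$, and has no Reeb annuli on $\gamma$. Each of its leaves meets a closed transversal or a transverse arc with ends on $R^{\uparrow}\cup R^{\downarrow}$. We may take it to be transverse to the fibres of $\gamma$. Regluing along $S$ gives a foliation of $Y_n\setminus\mathrm{int}\,U_k$ which is tangent to the tops and bottoms of $U_k$ and transverse to the fibres of $\bd_vU_k$.

We now discard $L$ and the part of $S$ in the interior of $U_k$, and extend the foliation over $U_k$ transversely to the fibres. A band is an interval bundle over a rectangle, and the foliation is prescribed only over two opposite sides. So it extends over the bands. This determines a foliation on the whole vertical boundary of the column. Its holonomy is an orientation-preserving homeomorphism of a compact interval, and every such homeomorphism is a commutator (cf.\ \cite{Ga2}). As $H$ has positive genus, the foliation extends over the column as a foliated interval bundle. We obtain a co-oriented foliation $\mathcal F$ of $Y_n$, which by \cite{Ca} may be assumed to have smooth leaves and a continuous tangent plane field.

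Suppose that $\mathcal F$ has a closed leaf. This leaf is null-homologous, so it separates $Y_n$, and evaluating the Euler class shows that it is a torus. If it met $U_k$ it would contain a copy of the genus two surface $H$. Hence it misses $U_k$, and therefore misses $S$ too. So it lies in the interior of $M$. Since it separates, it meets no closed transversal. Nor does it meet a transverse arc with ends on $R^{\uparrow}\cup R^{\downarrow}$, because the connected set $S\cup U_k$ lies on one side of it. This is a contradiction. Thus $\mathcal F$ has no closed leaves, and is taut.

Finally, suppose that $M$ contains a sphere which bounds no ball in $M$. The connected set $S\cup U_k$ lies on one side of this sphere, and since $Y_n$ is irreducible, that side is a ball. Replace the other side by a ball. The ambient manifold becomes $S^3$ and $M$ becomes irreducible. The maximality in Claim \ref{stop} persists, since surfaces can be pushed off the new ball. The construction above then gives a taut foliation of $S^3$, contrary to Novikov's theorem. So this case does not arise, and the proof is complete.
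\end{proof}

\end{document}
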